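\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheoremstyle{TheoremNum}{\topsep}{\topsep}{\itshape}{}{\bfseries}{.}{ }
  {\thmname{#1}\thmnote{ \bfseries #3}}
\theoremstyle{TheoremNum}
\newtheorem{reptheorem}{Theorem}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\bp}{\mathbf p}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sco}{\operatorname{sc}}

\begin{document}

\title[Pavings of multilinear forms]{Pavings of multilinear forms and
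polynomials on $\ell_p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bounded $d$-linear form on $\ell_{p_1}\times\dots\times\ell_{p_d}$ is paved by
a finite partition of $\N$ if its restriction to every piece has small norm.
For all $d\geq2$ and all $1<p_1,\dots,p_d<\infty$ we determine when the forms
with zero diagonal can be paved: this happens exactly when any $d-1$ of the
numbers $1/p_k$ have sum less than one. The number of pieces is then polynomial
in the inverse of the accuracy. Homogeneous polynomials of degree $d$ on $\ell_p$
can be paved if and only if $p>d-1$, and the Kadison--Singer extension property
holds for multilinear forms whenever $\sum_k1/p_k=1$. The bilinear case contains
the paving theorem of Marcus, Spielman and Srivastava and its analogue for every
$\ell_p$, $1<p<\infty$. The proof uses no spectral theory. It combines an iterated
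construction of containers with the Lov\'asz local lemma.
\end{abstract}

\maketitle

\section{Introduction}

Recall that an operator $T$ on a sequence space is {\sl paved} by a finite
partition of $\N$ if $\|P_ATP_A\|$ is a prescribed small fraction of $\|T\|$ for
every piece $A$, where $P_A$ is the coordinate projection. Anderson
\cite{anderson} showed that the problem of Kadison and Singer \cite{ks} amounts to
paving all operators on $\ell_2$ with zero diagonal, and Marcus, Spielman and
Srivastava \cite{mss} proved that this can be done. The corresponding statement
for $\ell_1$ and $c_0$ goes back to Bourgain. Koszmider and Mart\'\i nez-Celis
\cite{kmc} gave it a combinatorial proof, used it as a partition form of
Rosenthal's lemma on measures, and deduced that every nonprincipal ultrafilter
can supply the infinite set in that lemma. They call a statement of this kind a
{\sl paving lemma}, and they recall from \cite{bownik} the problem of whether the
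remaining spaces $\ell_p$ have one.

We find the exact range of validity of the paving lemma among all multilinear
forms on the reflexive spaces $\ell_p$. Let $d\geq 2$ and let
$\bp=(p_1,\dots,p_d)$, where $1<p_k<\infty$. By $\mathcal L(\bp)$ we denote the
space of bounded $d$-linear forms on $\ell_{p_1}\times\dots\times\ell_{p_d}$,
real or complex, with the norm
$$\|T\|=\sup\{|T(x^1,\dots,x^d)|:\ \|x^k\|_{p_k}\leq1\ \hbox{for all}\ k\}.$$
We say that $T$ has {\sl zero diagonal} if $T(e_i,\dots,e_i)=0$ for every basis
vector $e_i$. Nothing is assumed about other coefficients with repeated indices.
For $A\subseteq\N$ put $T_A(x^1,\dots,x^d)=T(P_Ax^1,\dots,P_Ax^d)$. The relevant
condition on $\bp$ is
$$\sum_{k\neq j}\frac1{p_k}<1\qquad\hbox{for every}\ j=1,\dots,d.\leqno(*)$$
Our main result is the following dichotomy.

\begin{reptheorem}[\ref{main}]
If $(*)$ holds, then there is $K=K(\bp)$ such that for every $0<\varepsilon<1$
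and every $T\in\mathcal L(\bp)$ with zero diagonal, $\N$ can be partitioned into
at most $(2/\varepsilon)^K$ sets $A$ with $\|T_A\|\leq\varepsilon\|T\|$.

If $(*)$ fails, then there is $T\in\mathcal L(\bp)$ with zero diagonal and
$\|T\|\leq4$ such that every finite partition of $\N$ has a piece $A$ with
$\|T_A\|\geq1$.
\end{reptheorem}

For $d=2$ condition $(*)$ always holds. So the theorem applies to all operators
from $\ell_p$ to $\ell_q$ with $1<p,q<\infty$, and this includes the problem
mentioned above. For $d\geq3$ there is a threshold. For example, trilinear forms
on $\ell_3\times\ell_3\times\ell_3$ can be paved, while those on
$\ell_2\times\ell_2\times\ell_q$ cannot, however large $q$ is. For a homogeneous
polynomial $f$ on $\ell_p$ let $\|f\|$ be the supremum of $|f|$ on the unit ball.

\begin{reptheorem}[\ref{polynomials}]
Let $d\geq2$ and $1\leq p<\infty$. The following are equivalent.
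\begin{enumerate}
\item For every bounded $d$-homogeneous polynomial $f$ on $\ell_p$ which vanishes
at the basis vectors, and every $\varepsilon>0$, there is a finite partition of
$\N$ into sets $A$ with $\|f\circ P_A\|\leq\varepsilon\|f\|$.
\item $p>d-1$.
\end{enumerate}
\end{reptheorem}

Thus on Hilbert space paving stops at degree two, but it holds in degree $d$ on
$\ell_d$. More generally, $(*)$ holds whenever $\sum_k1/p_k=1$. In that case the
diagonal forms $D_\lambda(x^1,\dots,x^d)=\sum_i\lambda_ix^1_i\cdots x^d_i$ make up
an isometric copy of $\ell_\infty$, and the question of Kadison and Singer can be
asked in its original terms.

\begin{reptheorem}[\ref{extension}]
Suppose that $\sum_k1/p_k=1$ and that $u$ is an ultrafilter on $\N$. The
functional $D_\lambda\mapsto\lim_u\lambda$ has exactly one extension of norm one
to $\mathcal L(\bp)$.
\end{reptheorem}

Extending the terminology of \cite{sobota, kmc}, call a family $\mathcal F$ of
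infinite subsets of $\N$ a {\sl $\bp$-Rosenthal family} if for every
$T\in\mathcal L(\bp)$ with zero diagonal and every $\varepsilon>0$ some
$A\in\mathcal F$ satisfies $\|T_A\|\leq\varepsilon\|T\|$.

\begin{reptheorem}[\ref{ultrafilters}]
All nonprincipal ultrafilters on $\N$ are $\bp$-Rosenthal families if and only if
$(*)$ holds.
\end{reptheorem}

Let us compare this with earlier work. Bourgain and Tzafriri \cite{bt1, bt2}
found large principal submatrices of small norm, and paved $n\times n$ matrices on
$\ell_2^n$ at random when the entries are polylogarithmically small in $1/n$.
Schechtman \cite{schechtman} obtained pavings in the Schatten norms with
$2<p<\infty$. Several proofs of the theorem of \cite{mss} which avoid interlacing
polynomials have appeared recently \cite{ej, kathuria, as, bansal}. They work with
determinants or with spectral potentials of matrices, which have no evident
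counterpart for the norm of a trilinear form. We are not aware of an earlier
paving theorem for these norms in degree $d\geq3$.

Our argument does not use \cite{mss}, and so it also gives a probabilistic proof
of the paving theorem on $\ell_2$, with a much larger number of pieces. It has
three parts. First, on any set of about $N$ coordinates a form with small
coefficients is nearly block diagonal, with blocks whose total size is
proportional to $N$ and which can be described, starting from one point in each
block, by far fewer than $N$ bits. This is proved by repeatedly shrinking the
blocks with the help of sparse random samples. Second, the local lemma gives one
coloring in which every color is rare in all blocks with short descriptions. This
takes care of vectors whose nonzero coordinates have comparable sizes. Third, a
general vector is built up from its largest coordinates to its smallest, and is
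corrected whenever the derivatives of the form at the partial sum become too
large.

Several ingredients are borrowed. Describing a large set by a small sample is the
idea behind Maurey's empirical method \cite{pisier} and the container method
\cite{bms, st}. Bilu and Linial \cite{bl} used the local lemma to bound norms of
signed adjacency matrices. Lemma \ref{sampling} rests on the hypercontractive
inequality of Keevash, Lifshitz, Long and Minzer \cite{kllm}, whose proof we
repeat in the form needed here. The counting in Lemma \ref{codes} is that of the
Koteck\'y--Preiss criterion \cite{kp}, and Lemma \ref{descartes} is a variant of
the Blanche Descartes construction (see \cite{kn}).

The matrices of \cite{kmc} are bilinear forms on $\ell_1\times c_0$, which lie on
the boundary of our range of exponents. We leave open the following.

\begin{question}
Which tuples $\bp$ admit a paving lemma if the exponents $1$ and $\infty$ are
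allowed? What is the optimal number of pieces for trilinear forms on $\ell_3$?
\end{question}

The paper is organized as follows. Section 2 collects elementary facts on forms,
random samples and codes. Section 3 contains the approximation by block diagonal
forms. In Section 4 we prove the paving lemma. In Section 5 we construct the
counterexamples and conclude Theorems \ref{main} and \ref{polynomials}. Section 6
concerns ultrafilters.

\section{Forms, samples and codes}

In Sections 2--4 the tuple $\bp$ satisfies $(*)$, and the scalars are real until
the last proof of Section 4. We write $[d]=\{1,\dots,d\}$, and $a\lesssim b$ means
that $a$ is at most $b$ times a constant depending only on $\bp$. Put
$$a_k=1/p_k,\qquad s=\sum_ka_k,\qquad \alpha=\tfrac12\min_ka_k.$$
By $(*)$ we can fix $0<\kappa\leq\alpha$ such that
$\beta=\max_k(s-a_k)+d\kappa<1$. Let $\nu=1/(1-\beta)$. The functions
$\varphi_k(m)=m^{a_k}\max(m,1/m)^\kappa$, with $\varphi_k(0)=0$, are increasing,
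and
\begin{equation}\label{phi}
\varphi_k(m)\leq m^\alpha\ \ (m\leq1),\qquad
\prod_{k\in B}\varphi_k(m)\leq m^\beta\leq m\ \ (m\geq1,\ B\subsetneq[d]).
\end{equation}

\subsection{Forms as polynomials}

Let $V$ be a finite set partitioned into $V_1,\dots,V_d$. For $x\in\R^V$ let $x^k$
be its restriction to $V_k$, and for $U\subseteq V$ let $x_U=\prod_{v\in U}x_v$.
Vectors are multiplied coordinatewise, and $[-1,1]^X$ is regarded as a set of
vectors in $\R^V$ supported in $X$. A set $U$ has {\sl type} $B\subseteq[d]$ if it
consists of one point of $V_k$ for each $k\in B$. Sets of type $[d]$ are called
{\sl edges}. A {\sl form} is a linear combination of the monomials $x_e$, where $e$
is an edge. We fix a form
$$P(x)=\sum_et_ex_e\qquad\hbox{with}\qquad |P(x)|\leq\prod_k\|x^k\|_{p_k}.$$
In particular $|t_e|\leq1$.

For a form $F$ let $F_B(z;y)$ be its value at the vector which equals $y$ on $V_k$
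for $k\in B$ and equals $z$ elsewhere. Writing $\partial_U$ for the mixed partial
derivative in the variables from $U$, we have
$F_B(z;y)=\sum_U\partial_UF(z)y_U$, the sum being over $U$ of type $B$. Moreover
\begin{equation}\label{expand}
F(z+y)=\sum_{B}F_B(z;y),\qquad F_B(z+u;y)=\sum_{B'\supseteq B}F_{B'}(z;w),
\end{equation}
where $w^k=y^k$ for $k\in B$ and $w^k=u^k$ otherwise. For $l\in X\subseteq V$
define
\begin{align*}
\|F\|_{z,X}&=\max\{|F(z+y)-F(z)|:\ y\in[-1,1]^X\},\\
\sco_F(z,X,l)&=\max\{|\partial_UF(z)|:\ l\in U\subseteq X,\ |U|<d\}.
\end{align*}
The second number is the {\sl score} of $l$. Part (4) of the next lemma is a weak
version of Littlewood's mixed norm inequality.

\begin{lemma}\label{basic}
Let $F$ be a form, $y,z\in\R^V$, $X\subseteq V$ and $\emptyset\neq B\subseteq[d]$.
\begin{enumerate}
\item If $y\in[-1,1]^X$, then $|F_B(z;y)|\leq\|F\|_{z,X}$. For every $y$ there are
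signs $\epsilon_k$ with $F(z+(\epsilon_ky^k)_k)-F(z)\leq-|F_B(z;y)|/2$.
\item If $R\geq1$ and $z'-z\in[-R,R]^X$, then
$\|F\|_{z',X}\lesssim R^d\|F\|_{z,X}$.
\item If $\cD$ is a family of disjoint subsets of $V$, then
$$\sum_{D\in\cD}|F_B(z;y1_D)|\leq\max_{\sigma\in\{\pm1\}^V}|F_B(z;\sigma y)|.$$
\item $\displaystyle\sum_{l\in X}\sco_F(z,X,l)\leq
d\sum_{\emptyset\neq B\subsetneq[d]}\ \max_{y\in[-1,1]^X}|F_B(z;y)|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The function $\epsilon\mapsto F(z+(\epsilon_ky^k)_k)-F(z)$ on $\{\pm1\}^d$ has
mean zero, and $F_B(z;y)$ is one of its Walsh coefficients. So its modulus has
mean at least $|F_B(z;y)|$, and its negative part has mean at least half of that.

(2) Expand $F(z'+y)$ and $F(z')$ around $z$ by \eqref{expand} and use (1).

(3) Independently for each $D$, choose signs $(\sigma_{D,k})_{k\in B}$ uniformly
among those whose product is the sign of $F_B(z;y1_D)$, and put
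$\sigma=\sigma_{D,k}$ on $D\cap V_k$. Give independent uniform signs to all other
points. If $U$ has type $B$ and lies in no $D$, then $\Ex\sigma_U=0$. Hence
$\Ex F_B(z;\sigma y)$ equals the left-hand side.

(4) Fix $B$ and $k\in B$, and write $F_B(z;y)=\sum_{l\in X\cap V_k}y_lf_l(y)$ for
$y\in[-1,1]^X$, where $f_l$ does not depend on $y^k$. Then $\sum_l|f_l(y)|$ is at
most the maximum of $|F_B(z;\cdot)|$ on $[-1,1]^X$. If $y$ consists of independent
uniform signs, then $\Ex|f_l(y)|\geq|\partial_UF(z)|$ whenever $U$ has type $B$
and $l\in U\subseteq X$. Now sum over $B$ and $k$.
\end{proof}

For $0<\eta\leq1$ let $G(\eta)$ be the graph on $V$ in which two distinct points
are adjacent if they belong to an edge $e$ with $|t_e|\geq\eta$.

\begin{lemma}\label{degree}
The degrees of $G(\eta)$ are at most $(d/\eta)^\nu$.
\end{lemma}
\begin{proof}
Let $X$ be the set of neighbors of $v\in V_j$ and let $z=1_{\{v\}}$. If $v\in e$,
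then $\partial_{e\setminus\{v\}}P(z)=t_e$, so $\sco_P(z,X,l)\geq\eta$ for all
$l\in X$. The only proper subset $B$ for which $P_B(z;\cdot)$ can be nonzero is
$[d]\setminus\{j\}$. Lemma \ref{basic}(4) gives
$\eta|X|\leq d|X|^{s-a_j}\leq d|X|^\beta$.
\end{proof}

Let $\cC$ be a family of disjoint subsets of $V$, not necessarily covering $V$.
The {\sl block diagonal part} of $F$ is $F^\cC(x)=\sum_{C\in\cC}F(x1_C)$. Let
$\Sigma(\cC)$ be the group of those $\sigma\in\{\pm1\}^V$ which are constant on
$C\cap V_k$ for all $C\in\cC$ and all $k$. We measure the distance from $F$ to
$F^\cC$ by
$$\Delta(F,\cC;z,X)=\max_{\sigma\in\Sigma(\cC)}\|F-F^\cC\|_{\sigma z,X}.$$

\begin{lemma}\label{coarsening}
Let $\cC$ and $\cE$ be disjoint families such that each member of $\cC$ is
contained in a member of $\cE$. If $R\geq1$ and $z'-z\in[-R,R]^X$, then
$$\Delta(F,\cE;z',X)\lesssim R^d\Delta(F,\cC;z,X).$$
\end{lemma}
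\begin{proof}
By Lemma \ref{basic}(2) we may assume that $z'=z$. Put $\widetilde F=F-F^\cC$, so
that $F-F^\cE=\widetilde F-\widetilde F^\cE$. Choose a random
$\sigma\in\Sigma(\cE)$ as in the proof of Lemma \ref{basic}(3), with $B=[d]$ and
all products equal to one. Then $\widetilde F^\cE(x)=\Ex\widetilde F(\sigma x)$.
Since $\Sigma(\cE)$ is a subgroup of $\Sigma(\cC)$, we get
$\Delta(F,\cE;z,X)\leq2\Delta(F,\cC;z,X)$.
\end{proof}

\subsection{Random samples}

\begin{lemma}\label{domination}
Let $R\geq1$. Every graph on a finite set $X$ has a set $Z\subseteq X$ with
$|Z|\leq2|X|/\sqrt R$ such that each point of degree at least $R$ is within
distance one of $Z$.
\end{lemma}
\begin{proof}
Take each point independently with probability $R^{-1/2}$, and add the points of
degree at least $R$ none of whose neighbors was taken. A point is added with
probability at most $e^{-\sqrt R}\leq R^{-1/2}$.
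\end{proof}

It is essential that the constant in the next lemma does not depend on $\theta$.

\begin{lemma}\label{sampling}
There is $\gamma=\gamma(d)>0$ with the following property. Let $\xi=(\xi_i)$ be a
finite sequence of independent $\{0,1\}$-valued random variables with mean
$\theta\in(0,1)$, and let $f$ be a polynomial of degree at most $d$ which is affine
in each variable. Then there is a set $S$ of indices, possibly empty, such that
$|\partial_Sf(\xi)|\geq|\Ex f(\xi)|/2$ with probability at least $\gamma$.
\end{lemma}
\begin{proof}
Choose $S$ which maximizes $m=\Ex(\partial_Sf(\xi))^2$ and put $g=\partial_Sf$.
Then $m\geq(\Ex f(\xi))^2$ and $\Ex(\partial_Wg(\xi))^2\leq m$ for all $W$. By the
Paley--Zygmund inequality it suffices to show that $\Ex g(\xi)^4\leq C_dm^2$.

Let $v=\theta(1-\theta)$, $\chi_i=\xi_i-\theta$ and
$\zeta_i=\theta+2\sqrt v\,\epsilon_i$, where the $\epsilon_i$ are independent
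uniform signs. Since $\Ex|\chi_i|^n\leq v$ for $n\geq2$, for real $a,b$ we have
$$\Ex(a+b\chi_i)^4\leq a^4+8va^2b^2+3vb^4\leq\Ex(a+2\sqrt v\,b\epsilon_i)^4+3vb^4.$$
Applying this to one variable after another we obtain
$$\Ex g(\xi)^4\leq\sum_W(3v)^{|W|}\,\Ex(\partial_Wg(\zeta))^4.$$
Bonami's inequality \cite[Section 9.1]{odonnell} states that
$\Ex q^4\leq9^d(\Ex q^2)^2$ for every polynomial $q$ of degree at most $d$ in
independent uniform signs. Write $g(\xi)=\sum_Y\hat g_Y\prod_{i\in Y}\chi_i$. By
orthogonality $\Ex(\partial_Wg(\zeta))^2\leq4^d\,\Ex(\partial_Wg(\xi))^2$ and
$$\sum_Wv^{|W|}\Ex(\partial_Wg(\xi))^2=\sum_W\sum_{Y\supseteq W}\hat g_Y^2v^{|Y|}
\leq2^dm.$$
Hence $\Ex g(\xi)^4\leq(3\cdot9\cdot16\cdot2)^dm^2$.
\end{proof}

\subsection{Codes}

\begin{definition}
A {\sl code} is a function $c$ from the nonempty subsets of $V$ to $[1,\infty]$
such that $\sum_{C\ni v}e^{-c(C)}\leq1$ for every $v\in V$.
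\end{definition}

One can think of $c(C)$ as the length of a description of $C$ addressed to someone
who knows one of its points. A family of sets is {\sl connected} if it is nonempty
and its intersection graph is connected.

\begin{lemma}\label{codes}
Let $\cS$ be a finite indexed family of nonempty subsets of $V$, with weights
$w(S)>0$ such that $\sum_{S\ni v}w(S)\leq1$ for every $v$. Let $n\geq1$ be an
integer and $0<\lambda\leq1/4$. Suppose that a rule assigns a set
$\Phi(\cK,M)\subseteq E$ to every connected $\cK\subseteq\cS$ with union $E$ and
every matrix $M\in\Z^{E\times[n]}$. Then there is a code $c$ such that, whenever
$\Phi(\cK,M)\neq\emptyset$,
\begin{equation}\label{length}
c(\Phi(\cK,M))\leq\sum_{S\in\cK}\Big(\log\frac1{\lambda w(S)}+5n\lambda|S|\Big)
+\sum_{M_{vj}\neq0}\log\frac{M_{vj}^2}\lambda.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Xi_m(v)$ be the sum of $\prod_{S\in\cK}\lambda w(S)e^{-\lambda|S|}$ over the
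families $\cK$ with at most $m$ members which are either empty, or connected with
$v\in\bigcup\cK$. We claim that $\Xi_m(v)\leq e^\lambda$. Clearly $\Xi_0(v)=1$.
Given a nonempty $\cK$ as above, let $\cK_0$ consist of its members containing
$v$. To each component of $\cK\setminus\cK_0$ assign a pair $(S,u)$, where
$S\in\cK_0$ and $u\in S$ is covered by that component. Different components get
different pairs. So by induction
$$\Xi_m(v)\leq\prod_{S\ni v}\Big(1+\lambda w(S)e^{-\lambda|S|}
\prod_{u\in S}\Xi_{m-1}(u)\Big)\leq\prod_{S\ni v}(1+\lambda w(S))\leq e^\lambda.$$

Define $c(C)$ as the infimum of the right-hand side of \eqref{length} over all
pairs with $\Phi(\cK,M)=C$. Then $c(C)\geq\log(1/\lambda)\geq1$. For fixed $\cK$,
$$\sum_M\prod_{M_{vj}\neq0}\frac{\lambda}{M_{vj}^2}\leq(1+4\lambda)^{n|E|}
\leq\prod_{S\in\cK}e^{4n\lambda|S|}.$$
Therefore $\sum_{C\ni v}e^{-c(C)}\leq\sup_m\Xi_m(v)-1\leq e^\lambda-1\leq1$.
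\end{proof}

\begin{lemma}\label{coloring}
Let $c$ be a code, let $0<\delta<1$, and let $\pi:V\to I$ be a map whose fibers
have at most $d$ points. There is a partition of $I$ into $r\lesssim\delta^{-4}$
sets such that for each piece $A$ and each nonempty $C\subseteq V$
$$|C\cap\pi^{-1}[A]|\leq d(\delta|C|+c(C)).$$
\end{lemma}
\begin{proof}
We use the local lemma in the following form \cite[Lemma 5.1.1]{alon-spencer}. If
each of finitely many events $\Omega_i$ is independent of the family of those
$\Omega_j$ with $j\notin\Gamma(i)$, and
$\Pr(\Omega_i)\leq x_i\prod_{j\in\Gamma(i)}(1-x_j)$ for some $x_i\in[0,1)$, then
with positive probability none of them occurs.

Color $I$ independently and uniformly with $r=\lceil(2de^2/\delta^2)^2\rceil$
colors. If $c(C)<\infty$, put $n=\lceil\delta|C|+c(C)\rceil\geq2$ and let
$\Omega_C$ be the event that $\pi[C]$ has $n$ points of one color. With
$x_C=\frac\delta{2d}e^{-c(C)}$ we have
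$$\Pr(\Omega_C)\leq\binom{|C|}nr^{1-n}\leq\Big(\frac e{\delta\sqrt r}\Big)^n
\leq\frac\delta{2d}e^{-n}\leq x_Ce^{-\delta|C|}.$$
The sum of $x_{C'}$ over all $C'$ meeting $\pi^{-1}[\pi[C]]$ is at most
$\delta|C|/2$. So the product of the corresponding numbers $1-x_{C'}$ is at least
$e^{-\delta|C|}$, and some coloring avoids all the events $\Omega_C$.
\end{proof}

\section{Localization of forms with small coefficients}

We shall approximate $P$ by a block diagonal form near a vector $h$ at which its
derivatives are under control. On a first reading one may take $h=0$. Then below
$g=0$, the families $\cC_2$ and $\cB_2$ are not needed, and Step 3 is immediate.

\begin{definition}
Let $N>0$ and $\Lambda\geq1$. A vector $h\in\R^V$ is {\sl $(N,\Lambda)$-tame} if
for every nonempty $B\subseteq[d]$ and every $y\in[-1,1]^V$
$$|P_B(h;y)|\leq\Lambda N\prod_{k\in B}\varphi_k\big(|\supp y^k|/N\big).$$
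\end{definition}

\begin{proposition}\label{localization}
There are $b_0,b,L_0>1$, depending only on $\bp$, such that for every $L\geq L_0$
there is a code $c_L$ with the following property. Put
$$Q_L(x)=\sum_{|t_e|<L^{-b_0}}t_ex_e.$$
Whenever $h$ is $(N,\Lambda)$-tame, $\supp h\subseteq X\subseteq V$,
$|X|\leq LN$ and $\|h\|_1\leq LN$, there is a family $\cC$ of disjoint nonempty
subsets of $V$ such that
$$\Delta(Q_L,\cC;h,X)\leq\frac{\Lambda N}L,\qquad
\sum_{C\in\cC}|C|\leq L^bN,\qquad\sum_{C\in\cC}c_L(C)\leq\frac NL.$$
The code $c_L$ depends on $P$, but not on $h$, $X$, $N$ or $\Lambda$.
\end{proposition}
\begin{proof}
We use the parameters
$$R=L^8,\quad\tau=L^{-2}R^{-d},\quad\rho=(L^{-13d}\tau)^{1/\alpha},\quad
\theta=\rho L^{-7},\quad\eta=\theta^{d+2},\quad J=\lceil L^2/\rho\rceil.$$
Define $b_0$ by $\eta=L^{-b_0}$, and put
$$b=3\nu b_0,\qquad L_1=1/\theta,\qquad L_2=L_1^{b+1},\qquad\lambda=L_2^{-b-1}.$$
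The numbers $b_0$ and $b$ depend only on $\bp$. We take $L_0$ so large that
constants depending on $\bp$, and the factor $\log L$, are absorbed by a spare
factor of $L$.

If $L$ is large enough in terms of $P$, then $Q_L=0$, and $\cC=\emptyset$ works
with $c_L\equiv\infty$. Since $L_2\geq L_1\geq L^2$, by downward induction it is
enough to prove the statement for $L$ assuming it for $L_1$ and $L_2$. Write
$Q=Q_L$, $G=G(\eta)$, and $Q_i=Q_{L_i}$, $G_i=G(L_i^{-b_0})$ for $i=1,2$.

Let $h,X,N,\Lambda$ be given. Let $g_v$ be an integer nearest to $h_v$ if
$|h_v|>R$, and let $g_v=0$ otherwise. Put $H=\supp g$. Then $h-g\in[-R,R]^X$, and
from $\|h\|_1\leq LN$ we get
\begin{equation}\label{large}
|H|\leq NL^{-7},\qquad\sum_{v\in H}\log g_v^2\lesssim NL^{-7}\log L.
\end{equation}
By \eqref{phi} and \eqref{expand}, $g$ is $(N,(2RL)^d\Lambda)$-tame, and hence
$(N,L^{10d}\Lambda)$-tame.

\medskip\noindent{\it Step 1: preliminary blocks.}
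Apply the statement for $L_1$ to $h$ and $X$, obtaining $\cC_1$. Let
$Z_1\subseteq X$ be given by Lemma \ref{domination} for the restriction of $G_1$
to $X$, so that $|Z_1|\leq2NL^{-3}$. Let $\cB_1$ consist of the balls of radius
two in $G_1$ with centers in $Z_1\cup H$. Put
$$Y=\bigcup\cC_1\cup\bigcup\cB_1,\qquad X'=X\cup Y.$$
Note that $H\subseteq Y$. By Lemma \ref{degree}, $|X'|\lesssim L_1^bN$, so
$|X'|\leq L_2N$. Apply the statement for $L_2$ to $h$ and $X'$, obtaining $\cC_2$.
Let $\cB_2$ consist of the balls of radius one in $G_2$ with centers in $H$.

Call the members of $\cC_1,\cB_1,\cC_2,\cB_2$ {\sl parts}, and label each part by
the family it comes from. Split the family of all parts into connected components.
Their unions form a disjoint family $\cE$. Let $\cD$ consist of the nonempty sets
$E\cap Y$ with $E\in\cE$. Observe that $E\cap Y$ is the union of the parts from
$\cC_1$ and $\cB_1$ in the component of $E$. The blocks in $\cD$ may be too large,
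and our task is to shrink them.

\medskip\noindent{\it Step 2: we have}
\begin{equation}\label{defectD}
\Delta(Q,\cD;g,X)\leq\tau\Lambda N.
\end{equation}
Indeed, Lemma \ref{coarsening} gives
$\Delta(Q_1,\cD;g,X)\lesssim R^d\theta\Lambda N$, so this quantity is at most
$\tau\Lambda N/2$. The form $Q-Q_1$ involves the edges with
$L_1^{-b_0}\leq|t_e|<\eta$, and only those contained in $X$ matter. If such an
edge meets $H$, or contains a point with at least $R$ neighbors in $X$ in the graph
$G_1$, then it lies in a member of $\cB_1$, and so in a member of $\cD$. There are
at most $|X|R^d$ other edges of this kind, and $g$ vanishes on them. Thus
$\Delta(Q-Q_1,\cD;g,X)\leq LNR^d\eta\leq\tau\Lambda N/2$.

\medskip\noindent{\it Step 3: for nonempty $B$ and $y\in[-1,1]^{X'}$ we have}
\begin{equation}\label{localtame}
\sum_{D\in\cD}|P_B(g1_D;y1_D)|\leq
\Lambda N\Big(L^{10d}\prod_{k\in B}\varphi_k\big(|\supp y^k|/N\big)+\theta\Big).
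\end{equation}
By Lemma \ref{basic}(3) and the tameness of $g$, the first term on the right bounds
$\sum_D|P_B(g;y1_D)|$. Let $D=E\cap Y$. The difference
$P_B(g;y1_D)-P_B(g1_D;y1_D)$ is the contribution of the edges whose subset of type
$B$ lies in $D$ and whose other points lie in $H$, but not all in $D$. Since
$H\cap E=H\cap D$, the last requirement says that the edge lies in no member of
$\cE$. As such an edge meets $H$, the choice of $\cB_2$ forces $|t_e|<L_2^{-b_0}$.
So the difference equals $(Q_2-Q_2^\cE)_B(g;y1_D)$. By Lemma \ref{basic}(1),(3)
and Lemma \ref{coarsening}, the moduli of these differences sum to at most
$$\Delta(Q_2,\cE;g,X')\lesssim R^d\Lambda N/L_2.$$
Since $R^d/L_2\leq\theta/L$, this proves \eqref{localtame}.

\medskip\noindent{\it Step 4: small sets carry little of the gradient.}
Put $F=Q^\cD$. Consider the graph on $X\cap Y$ in which two points are adjacent if
they are adjacent in $G$ and lie in the same member of $\cD$. Lemma
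\ref{domination} gives a set $Z$ for it with $|Z|\leq2NL^{-3}$. Let $Y_0$ be the
set of those $l\in Y$ which are equal, or adjacent in $G$, to a point of $Z\cup H$
lying in the same member of $\cD$. We claim that
\begin{equation}\label{smallsets}
\sum_{l\in W}|\partial_lF(g+y)|\leq\tau\Lambda N/2
\end{equation}
whenever $y\in[-1,1]^X$, $W\subseteq(X\cap Y)\setminus Y_0$ and $|W|\leq\rho N$.

If $l\in W\cap D$, then at most $R^d$ edges $e\subseteq X\cap D$ with
$|t_e|\geq\eta$ contain $l$, and they all miss $H$. Hence
$|\partial_lF(g+y)|\leq|\partial_lP((g+y)1_D)|+R^d$. Fix $k$, and let $w$ be
obtained from $y$ by replacing $y^k$ with suitable signs on $W\cap V_k$ and zeros
on the rest of $V_k$. Then by \eqref{expand}
$$\sum_D\sum_{l\in W\cap D\cap V_k}|\partial_lP((g+y)1_D)|
=\sum_{B\ni k}\sum_DP_B(g1_D;w1_D).$$
By \eqref{localtame} and \eqref{phi} this is
$\lesssim\Lambda N(L^{11d}\rho^\alpha+\theta)$. So the left-hand side of
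\eqref{smallsets} is
$\lesssim\Lambda N(L^{11d}\rho^\alpha+\theta+R^d\rho)\lesssim L^{-2d}\tau\Lambda N$,
which proves the claim.

\medskip\noindent{\it Step 5: samples.}
For $u\in\{0,\pm1/\theta\}^X$ put
$$W(u)=\bigcup_{D\in\cD}\{l\in D:\ \sco_Q((g+u)1_D,D,l)\geq\theta^{d+1}\Lambda\}.$$
We shall find $u_1,\dots,u_J$ of this form with
$\sum_j|\supp u_j|\leq NL^{-3}$ such that the set
$Y^*=Y_0\cup W(u_1)\cup\dots\cup W(u_J)$ satisfies
\begin{equation}\label{outside}
\sum_{l\in X\setminus Y^*}|\partial_lF(g+y)|\leq\tau\Lambda N
\qquad\hbox{for all}\ y\in[-1,1]^X.
\end{equation}

Suppose that $u_1,\dots,u_j$ have been chosen, and that \eqref{outside} fails for
some $y$ when $Y^*$ is replaced by $Y_j=Y_0\cup W(u_1)\cup\dots\cup W(u_j)$. The
sum is convex in each coordinate of $y$, so we may take $y\in\{\pm1\}^X$. Let
$$W=\{l\in X\setminus Y_j:\ |\partial_lF(g+y)|\geq\tau\Lambda/(2L)\}.$$
Then $W\subseteq Y$. The points outside $W$ contribute at most $\tau\Lambda N/2$
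to the sum, so $|W|>\rho N$ by \eqref{smallsets}.

Let $u=\xi y/\theta$, where $(\xi_v)_{v\in X}$ are independent $\{0,1\}$-valued
variables with mean $\theta$. For $l\in W\cap D$ apply Lemma \ref{sampling} to
$f(\xi)=\partial_lF(g+u)$, whose mean is $\partial_lF(g+y)$. With probability at
least $\gamma$ there is $U\ni l$ such that
$$|\partial_UF(g+u)|\geq\theta^d\tau\Lambda/(4L)\geq\theta^{d+1}\Lambda>\eta.$$
Necessarily $U\subseteq D$, so $\partial_UF(g+u)=\partial_UQ((g+u)1_D)$. Also
$|U|<d$, because the coefficients of $F$ are smaller than $\eta$ in modulus. Thus
$l\in W(u)$ with probability at least $\gamma$. Since
$\Ex|\supp u|\leq\theta LN$, some value $u_{j+1}$ of $u$ satisfies
$$|W\cap W(u_{j+1})|\geq\frac{\gamma\rho N}2+\frac{\gamma\rho}{2\theta L}
|\supp u_{j+1}|.$$
The sets on the left which arise at different stages are disjoint subsets of $X$.
So the process stops after at most $2L/(\gamma\rho)\leq J$ stages, and
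$\sum_j|\supp u_j|\leq2\theta L^2N/(\gamma\rho)\leq NL^{-3}$. We complete the list
to length $J$ by zero vectors, which preserves \eqref{outside}.

Let $\cC$ consist of the nonempty sets $D\cap Y^*$ with $D\in\cD$. It remains to
check the three inequalities of the proposition.

\medskip\noindent{\it Step 6: the error.}
We have $Q^\cC(x)=F(x1_{Y^*})$ and $H\subseteq Y^*$. Each $\sigma\in\Sigma(\cC)$
agrees on $Y^*$ with some $\sigma'\in\Sigma(\cD)$, and then $\sigma g=\sigma'g$.
Since $F$ is block diagonal,
$|\partial_lF(\sigma'g+y)|=|\partial_lF(g+\sigma'y)|$. So \eqref{outside} and the
mean value theorem give, for $y\in[-1,1]^X$,
$$|(F-Q^\cC)(\sigma g+y)|=|F(\sigma'g+y)-F(\sigma'g+y1_{Y^*})|\leq\tau\Lambda N,$$
and the left-hand side vanishes for $y=0$. Together with \eqref{defectD} this
yields $\Delta(Q,\cC;g,X)\leq2\tau\Lambda N$. By Lemma \ref{coarsening},
$\Delta(Q,\cC;h,X)\lesssim R^d\tau\Lambda N=\Lambda NL^{-2}$.

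\medskip\noindent{\it Step 7: the size.}
Let $W_j'$ be defined like $W(u_j)$, with $P$ in place of $Q$. If
$l\in W(u_j)\setminus W_j'$, then $\partial_U(P-Q)((g+u_j)1_D)\neq0$ for some
$D$ and some $U\ni l$ with $|U|<d$. So $l$ is adjacent in $G$ to a point of
$H\cup\supp u_j$. By Lemma \ref{degree},
$|Y^*\setminus\bigcup_jW_j'|\lesssim\eta^{-\nu}N$.

Fix $j$ and suppose that $m=|W_j'|/N\geq1$. A set $U\subseteq D$ which witnesses
that $l\in W_j'$ is itself contained in $W_j'$. Applying Lemma \ref{basic}(4) to
each set $W_j'\cap D$ we obtain
$$\theta^{d+1}\Lambda Nm\leq d\sum_{\emptyset\neq B\subsetneq[d]}\
\max_{y\in[-1,1]^{W_j'}}\sum_D|P_B((g+u_j)1_D;y1_D)|.$$
Expand the terms on the right around $g1_D$ by \eqref{expand}. The vector
$\theta u_j$ belongs to $[-1,1]^X$ and has at most $N$ nonzero coordinates. Since
$B\neq[d]$, \eqref{localtame} and \eqref{phi} show that the right-hand side is
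$\lesssim\theta^{-d}L^{10d}\Lambda Nm^\beta$. Hence
$m\leq\theta^{-(2d+2)\nu}$. As $J\leq1/\theta$, we conclude that
$|Y^*|\lesssim\eta^{-2\nu}N$, and so $|Y^*|\leq\eta^{-3\nu}N=L^bN$.

\medskip\noindent{\it Step 8: the code.}
Let $\cS$ be the family of all possible labeled parts. For $i=1,2$ it contains
each set $C$ with $c_{L_i}(C)<\infty$, with weight $e^{-c_{L_i}(C)}/4$. It also
contains all balls of radius two in $G_1$ and all balls of radius one in $G_2$,
with weight $\lambda$. By Lemma \ref{degree} a point lies in at most
$1/(4\lambda)$ balls of each kind, so the weights are as in Lemma \ref{codes}.

Let $\cK$ be one of the components from Step 1, let $E$ be its union, and let
$D=E\cap Y$. Form the integer matrix $M$ whose $J+3$ columns are the restrictions
to $E$ of $g$, $1_Z$, $\theta u_1,\dots,\theta u_J$, and a column with the single
nonzero entry $1+n_E$, where $n_E=|D\cap\bigcup_jW(u_j)|$. The set $D\cap Y^*$ can
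be recovered from $(\cK,M)$. Namely, $\cK$ determines $D$, the first two columns
determine $D\cap Y_0$, and $D\cap\bigcup_jW(u_j)$ consists of the $n_E$ points
$l\in D$ with the largest values of $\max_j\sco_Q((g+u_j)1_D,D,l)$. This rule does
not refer to $h$, $X$, $N$ or $\Lambda$. Let $\Phi$ be this rule, with value
$\emptyset$ where it does not apply, and let $c_L$ be the code given by Lemma
\ref{codes} with $n=J+3$.

Sum \eqref{length} over the components, noting that
$\log(1/\lambda)\lesssim\log L$. Since codes are at least one,
$|\cC_i|\leq\sum_{C\in\cC_i}c_{L_i}(C)\leq N/L_i$. So there are
$\lesssim NL^{-3}$ parts, and the terms $\log(1/(\lambda w(S)))$ sum to
$\lesssim NL^{-3}\log L$. The total size of the parts is $\lesssim L_2^bN$, so the
terms $5n\lambda|S|$ sum to $\lesssim JN/L_2\leq NL^{-3}$. By \eqref{large} and the
bounds on $Z$ and the $u_j$, the first $J+2$ columns contribute
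$\lesssim NL^{-3}\log L$. So does the last one, because
$\log(1+n_E)\leq\log(1/\lambda)+2\lambda|E|$. Altogether
$\sum_{C\in\cC}c_L(C)\lesssim NL^{-3}\log L$, and the sum is at most $N/L$.
\end{proof}

\section{The paving lemma for multilinear forms}

We keep $b_0$ and $b$ from Proposition \ref{localization}, and we enlarge
$L_0=L_0(\bp)$ when necessary.

\begin{lemma}\label{onestep}
Suppose that $L\geq L_0$, that $|t_e|<L^{-b_0}$ for all $e$, and that the fibers of
$\pi:V\to I$ have at most $d$ points. There is a partition of $I$ into
$\lesssim L^{4b+4}$ sets such that each piece $A$ has the following property. If
$h$ is $(N,\Lambda)$-tame, $y\in[-1,1]^{\pi^{-1}[A]}$, $\|h\|_1\leq LN$ and
$|\supp h\cup\supp y|\leq LN$, then
$$|P(h+y)-P(h)|\lesssim L^{-\alpha}\Lambda N.$$
\end{lemma}
\begin{proof}
Apply Lemma \ref{coloring} to $c_L$ and $\delta=L^{-b-1}$. Given $h$ and $y$, take
$\cC$ from Proposition \ref{localization} for $X=\supp h\cup\supp y$, and let $y'$
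be the restriction of $y$ to $\bigcup\cC$. Since $P=Q_L$ and
$P^\cC(h+y)=P^\cC(h+y')$, we have $|P(h+y)-P(h+y')|\leq2\Lambda N/L$. Moreover
$$|\supp y'|\leq d\sum_{C\in\cC}(\delta|C|+c_L(C))\leq2dN/L.$$
Tameness and \eqref{phi} give $|P(h+y')-P(h)|\leq2^d(2d/L)^\alpha\Lambda N$.
\end{proof}

The vector formed by the large coordinates of a unit vector need not be tame.
However, a failure of tameness provides a small perturbation which decreases $P$ by
a large amount. As $P$ is bounded, this cannot happen often. The next proof makes
this precise.

\begin{proposition}\label{gluing}
Assume that $s\geq1$, and let $A$ be a piece of the partition from Lemma
\ref{onestep}. Suppose that for every $k$ we have $\|x^k\|_{p_k}\leq1$, and that
$\pi(v)\in A$ whenever $v\in V_k$ and $0<|x_v|^{p_k}\leq1/2$. Then
$|P(x)|\lesssim L^{-\alpha^2}$.
\end{proposition}
\begin{proof}
We may assume that $x\neq0$. For integers $t\geq0$ let $x_{[t]}$ be the restriction
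of $x$ to those $v\in V_k$, $k\in[d]$, for which
$2^{-t-1}<|x_v|^{p_k}\leq2^{-t}$. The numbers $m_t=2^{-t}|\supp x_{[t]}|$ have sum
at most $2d$. We replace them by a slowly varying majorant. Let
$\omega=\min(\kappa,1-\beta)/4$ and $\mu_t=\sum_{t'}2^{-\omega|t-t'|}m_{t'}$. Then
$$m_t\leq\mu_t,\qquad\sum_t\mu_t\lesssim1,\qquad
\mu_{t'}\leq2^{\omega|t-t'|}\mu_t.$$
Put $K=L^{\alpha/2}$, $N_t=2^t\mu_t$, $\Lambda_t=K2^{t(s-1)}\geq1$ and
$S_tz=(2^{ta_k}z^k)_k$. Note that
$$P(S_tz)=2^{ts}P(z),\qquad 2^{-ts}\Lambda_tN_t=K\mu_t.$$

We construct integers $0=t_0<t_1<\cdots$, numbers $M_j\geq1$ and vectors $h_0=0$,
$h_{j+1}=h_j+y_j$. We stop as soon as $x_{[t]}=0$ for all $t\geq t_j$. Write
$t=t_j$.

If $t=0$ or $S_th_j$ is $(N_t,\Lambda_t)$-tame, call step $j$ {\sl regular}, and put
$y_j=x_{[t]}$, $M_j=1$ and $t_{j+1}=t+1$.

Otherwise call the step a {\sl correction}. There are $B$ and $w\in[-1,1]^V$ which
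violate the definition of tameness. The numbers $n_k=|\supp w^k|/N_t$, $k\in B$,
are then positive. Put $M_j=\prod_{k\in B}\max(n_k,1/n_k)$. Let
$\tilde w^k=n_k^{-a_k}w^k$ for $k\in B$ and $\tilde w^k=0$ otherwise, so that
$|P_B(S_th_j;\tilde w)|>\Lambda_tN_tM_j^\kappa$. By Lemma \ref{basic}(1), after
changing the signs of some $\tilde w^k$ the vector $y_j=S_t^{-1}\tilde w$ satisfies
\begin{equation}\label{gain}
P(h_j+y_j)-P(h_j)\leq-K\mu_tM_j^\kappa/2.
\end{equation}
Put $t_{j+1}=t+1+\lceil2\log_2M_j\rceil$. The vectors $x_{[t']}$ with
$t_j\leq t'<t_{j+1}$ are skipped.

In both cases, for each $k$ there is $n=n_{j,k}\in[1/M_j,M_j]$ such that
\begin{equation}\label{atom}
|\supp y_j^k|\leq n2^{t_j}\mu_{t_j},\qquad\|y_j^k\|_\infty\leq(n2^{t_j})^{-a_k}.
\end{equation}
In particular $\|y_j^k\|_{p_k}\lesssim1$. Let $\Gamma_j$ be the sum of
$\mu_{t_i}M_i^\kappa$ over the corrections $i<j$. We claim that
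\begin{align}
P(h_j)+K\Gamma_j/2&\lesssim1/K,\label{value}\\
\Big\|h_j^k-\sum_{t<t_j}x_{[t]}^k\Big\|_{p_k}^{p_k}&\lesssim\Gamma_j
\qquad\hbox{for every}\ k.\label{distance}
\end{align}

To prove \eqref{value}, let $i<j$ and $q=t_j-t_i$. Then $M_i\leq2^{q/2}$, so
\eqref{atom} gives
$$|\supp y_i^k|\leq2^{-q(1/2-\omega)}N_{t_j},\qquad
\|(S_{t_j}y_i)^k\|_1\leq2^{-q((1-a_k)/2-\omega)}N_{t_j}.$$
Since $a_k\leq\beta$, both bounds decay geometrically in $q$. Hence $|\supp h_j|$
and $\|S_{t_j}h_j\|_1$ are $\lesssim N_{t_j}$. At a regular step with
$t=t_j\geq1$, the vector $S_tx_{[t]}$ lies in $[-1,1]^{\pi^{-1}[A]}$ and has at most
$N_t$ nonzero coordinates. So Lemma \ref{onestep} applies to $S_th_j$ and
$S_tx_{[t]}$, and gives
$$|P(h_{j+1})-P(h_j)|\lesssim L^{-\alpha}K\mu_t=\mu_t/K.$$
The vector $x_{[0]}$ has at most one nonzero coordinate in each $V_k$, so
$|P(h_1)|\leq L^{-b_0}\leq1/K$. Adding these estimates and \eqref{gain} we get
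\eqref{value}.

To prove \eqref{distance}, note first that for a correction $i$
$$\sum_{t_i\leq t<t_{i+1}}\|x_{[t]}^k\|_{p_k}^{p_k}\leq
\sum_{t_i\leq t<t_{i+1}}\mu_t\lesssim\mu_{t_i}M_i^{2\omega}
\leq\mu_{t_i}M_i^\kappa.$$
This bounds the contribution of the skipped vectors, whose supports are disjoint.
It remains to consider the sum of the $y_i^k$ over the corrections $i<j$. Put
$r_i=t_i+\log_2n_{i,k}$. Fix $v\in V_k$, and for the moment let $i$ range only over
the corrections $i<j$ with $y_i(v)\neq0$, assuming that there are some. Let
$r=\min_i(r_i-\kappa\log_2M_i)$. Then
$r_i-r\geq\kappa\log_2M_i\geq\kappa|r_i-t_i|$, and therefore
$|t_i-r|\leq(1+1/\kappa)(r_i-r)$. As the $t_i$ are distinct integers,
$$\sum_i|y_i(v)|\leq\sum_i2^{-a_kr_i}\leq
2^{-a_kr}\sum_i2^{-a_k\kappa|t_i-r|/(1+\kappa)}\lesssim2^{-a_kr}.$$
So $|\sum_iy_i(v)|^{p_k}\lesssim2^{-r}\leq\sum_i2^{-r_i}M_i^\kappa$. Summing over
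$v$ and using $|\supp y_i^k|\leq2^{r_i}\mu_{t_i}$ we get \eqref{distance}.

We have $\Gamma_0=0$. Suppose that $\Gamma_j\leq1$. By \eqref{distance} and
\eqref{atom}, $\|h_{j+1}^k\|_{p_k}\lesssim1$ for all $k$, and so
$|P(h_{j+1})|\lesssim1$. Then \eqref{value} gives $\Gamma_{j+1}\lesssim1/K$, with a
constant independent of $j$. In particular $\Gamma_{j+1}\leq1$ if $L_0$ is large.
By induction $\Gamma_j\lesssim1/K$ for all $j$. So the last vector $h$ of the
construction satisfies $P(h)\lesssim1/K$ and
$\|x^k-h^k\|_{p_k}\lesssim K^{-a_k}\leq K^{-2\alpha}$. By multilinearity
$P(x)\lesssim K^{-2\alpha}=L^{-\alpha^2}$. Changing the sign of $x^1$ gives the same
bound for $-P(x)$.
\end{proof}

\begin{proposition}\label{positive}
If $(*)$ holds, then there is $K=K(\bp)$ such that for every $0<\varepsilon<1$
and every $T\in\mathcal L(\bp)$ with zero diagonal, $\N$ can be partitioned into
at most $(2/\varepsilon)^K$ sets $A$ with $\|T_A\|\leq\varepsilon\|T\|$.
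\end{proposition}
\begin{proof}
A complex form is $T_1+iT_2$, where $T_1,T_2$ have real coefficients and real norms
at most $\|T\|$. The complex norm of a form with real coefficients is at most $2^d$
times its real norm. Taking a common refinement, we may therefore assume that the
scalars are real. Since $[r]^\N$ is compact and finitely supported vectors are
dense, we may also replace $\N$ by a finite set $I$. Let $\|T\|=1$.

Put $V_k=I\times\{k\}$, let $\pi:V\to I$ be the projection, and let
$P(x)=T(x^1,\dots,x^d)$. For $0<\eta\leq1$, join two distinct points of $I$ if they
are the projections of points adjacent in $G(\eta)$. By Lemma \ref{degree}, $I$
splits into $\lesssim\eta^{-\nu}$ independent sets of this graph. Because the
diagonal is zero, all coefficients of $T$ on an independent set are smaller than
$\eta$ in modulus. We treat each of these sets separately. So, at the price of a
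factor $\lesssim\eta^{-\nu}$ in the number of pieces, we may assume that
$|t_e|<\eta$ for all $e$.

If $s\geq1$, take $L\geq L_0$ and $\eta=L^{-b_0}$. Lemma \ref{onestep} and
Proposition \ref{gluing} give $\lesssim L^{4b+4}$ pieces $A$ with
$\|T_A\|\lesssim L^{-\alpha^2}$. It remains to let $L$ be a large constant multiple
of $\varepsilon^{-1/\alpha^2}$.

If $s<1$, put $p_{d+1}=1/(1-s)$. The reciprocals of $p_1,\dots,p_{d+1}$ sum to one,
so the longer tuple satisfies $(*)$. Add a set $V_{d+1}=\{\star\}$, map $\star$ to a
new point of $I$, and consider the form $P(x)x_\star$. It has the same norm and the
same coefficients as $P$. Now argue as before, with the constants of the longer
tuple and with $x_\star=1$. This is allowed, since Proposition \ref{gluing} imposes
no condition on the color of a coordinate of modulus one.
\end{proof}

\section{Forms which cannot be paved}

The constructions of this section work over both fields. We begin with three
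lemmas.

\begin{lemma}\label{descartes}
Let $n,k_1,\dots,k_r$ be positive integers. There are a finite set $W$ and a family
of tuples $(X,Y_1,\dots,Y_r)$ such that:
\begin{enumerate}
\item each tuple consists of disjoint subsets of $W$ with $|X|=n$ and $|Y_j|=k_j$;
\item the sets $X$ of different tuples are disjoint;
\item for every coloring $W\to[r]$ there is a tuple in which, for each color $j$
occurring in $X$, all points of $Y_j$ have color $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k=\sum_jk_j$ and let $W_0$ have $k$ points. To get $W_{i+1}$ from $W_i$,
consider every sequence $(Y_j)$ of disjoint subsets of $W_i$ with $|Y_j|=k_j$. For
each of them add $k$ new disjoint sets $X$ of size $n$, and record the $k$
resulting tuples. Put $W=W_{r+1}$.

Given a coloring, let $J_i$ be the set of those colors $j$ which occur at least
$k_j$ times in $W_i$. For some $i\leq r$ we have $J_i=J_{i+1}$. Choose $(Y_j)$ in
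$W_i$ such that $Y_j$ has color $j$ for all $j\in J_i$. Fewer than $k$ points of
$W_{i+1}$ have colors outside $J_i$. So one of the $k$ sets $X$ added to $W_i$ for
$(Y_j)$ contains no such point.
\end{proof}

\begin{lemma}\label{systems}
For $1\leq p<\infty$ and every positive integer $n$ there are $m$, unit vectors
$z_1,\dots,z_n\in\ell_p^m$ and functionals $f_1,\dots,f_n$ biorthogonal to them,
such that $\sum_a|f_a(z)|^2\leq\|z\|_p^2$ for all $z$.
\end{lemma}
\begin{proof}
For $p\leq2$ take the unit vector basis. For $p>2$ let $m\geq n$ be a power of two,
let $\chi_a$ be distinct Walsh functions on $[m]$, and put $z_a=m^{-1/p}\chi_a$ and
$f_a(z)=m^{1/p-1}\langle z,\chi_a\rangle$. Then
$\sum_a|f_a(z)|^2\leq m^{2/p-1}\|z\|_2^2\leq\|z\|_p^2$.
\end{proof}

An {\sl $(m,q)$-array} is a set $Y\subseteq\N$ together with a partition into $m$
numbered blocks of size $q$. For $y\in\ell_p$ let $A_Yy\in\ell_p^m$ be the sequence
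of the sums of $y$ over the blocks, multiplied by $q^{1/p-1}$. Every unit vector of
$\ell_p^m$ is of the form $A_Yy$ for a unit vector $y$ supported in $Y$. Let
$|y|_{m,q}$ be the supremum of $\|A_Yy\|_p$ over all $(m,q)$-arrays.

\begin{lemma}\label{scales}
For $1<p<\infty$ and positive integers $m_1,\dots,m_r$ there are $q_1,\dots,q_r$
such that $(\sum_j|y|_{m_j,q_j}^p)^{1/p}\leq2\|y\|_p$ for all $y\in\ell_p$.
\end{lemma}
\begin{proof}
We have
$|y|_{m,q}\leq\min(\|y\|_p,\ q^{1/p-1}\|y\|_1,\ (mq)^{1/p}\|y\|_\infty)$. Put
$n_0=0$, and choose recursively $q_j$ and then $n_j>n_{j-1}$ so that
$(n_{j-1}/q_j)^{1-1/p}$ and $(m_jq_j/n_j)^{1/p}$ are at most $2^{-j-1}$. Split $y$
into its $n_{j-1}$ largest coordinates, the vector $y^{(j)}$ formed by the next
$n_j-n_{j-1}$, and the rest. The three bounds give
$|y|_{m_j,q_j}\leq\|y^{(j)}\|_p+2^{-j}\|y\|_p$. The vectors $y^{(j)}$ have disjoint
supports, and the lemma follows.
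\end{proof}

\begin{proposition}\label{trilinear}
Let $1<p_1,p_2<\infty$, $1/p_1+1/p_2\geq1$ and $1\leq p_3<\infty$. For every $r$
there are a finite set $I$ and a trilinear form $T$ on
$\ell_{p_1}(I)\times\ell_{p_2}(I)\times\ell_{p_3}(I)$, with zero diagonal and
$\|T\|\leq4$, such that in every coloring $I\to[r]$ some color class supports unit
vectors $x,y,z$ with $T(x,y,z)=1$. If $p_3=1$, then $z$ can be taken to be a basis
vector.
\end{proposition}
\begin{proof}
By symmetry we may assume that $p_1\leq2$. Let $k_1,\dots,k_r$ be given by Lemma
\ref{scales} for $p_1$ and the sequence $1,\dots,1$, and put $n=\sum_jk_j$. For each
$j$ take a system of $\binom n{k_j}$ functionals on $\ell_{p_2}^{m_j}$ as in Lemma
\ref{systems}. Let $q_1,\dots,q_r$ be given by Lemma \ref{scales} for $p_2$ and
$m_1,\dots,m_r$. Apply Lemma \ref{descartes} to $n$ and the numbers $m_jq_j$,
obtaining $W\subseteq\N$, and regard each $Y_j$ as an $(m_j,q_j)$-array.

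Let $\cS_j$ be the family of all $k_j$-element subsets of the sets $X$. For each
tuple $(X,Y_1,\dots,Y_r)$ index the $j$-th system as $(f_{j,S})$ by the members
$S\subseteq X$ of $\cS_j$. Define bilinear maps
$\Psi_j:\ell_{p_1}(W)\times\ell_{p_2}(W)\to\ell_2(\cS_j)$ by
$$\Psi_j(x,y)_S=A_Sx\cdot f_{j,S}(A_{Y_j}y),$$
where $Y_j$ comes from the tuple with $S\subseteq X$, and $S$ is regarded as a
$(1,k_j)$-array. Since $p_1\leq2$,
$$\|\Psi_j(x,y)\|_2\leq\Big(\sum_X|x1_X|_{1,k_j}^2\Big)^{1/2}|y|_{m_j,q_j}
\leq\Big(\sum_X|x1_X|_{1,k_j}^{p_1}\Big)^{1/p_1}|y|_{m_j,q_j}.$$
As $1/p_1+1/p_2\geq1$, H\"older's inequality and Lemma \ref{scales} give
\begin{equation}\label{psi}
\sum_j\|\Psi_j(x,y)\|_2\leq4\|x\|_{p_1}\|y\|_{p_2}.
\end{equation}
Given a coloring $W\to[r]$, take a tuple as in Lemma \ref{descartes}(3). Since
$n=\sum_jk_j$, for some $j$ there is $S\in\cS_j$ of color $j$ inside $X$. Then $Y_j$
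has color $j$ too. So the $j$-th color class supports unit vectors $x,y$ with
$\Psi_j(x,y)_S=1$.

Next take systems $(g_{j,S})_{S\in\cS_j}$ of functionals on $\ell_{p_3}^{m_j'}$ as
in Lemma \ref{systems}. Apply Lemma \ref{descartes} again, to $|W|$ and the numbers
$m_j'$. This gives a set $I$ and tuples $(W',Z_1,\dots,Z_r)$. Identify each $W'$
with $W$ and each $Z_j$ with $[m_j']$, and put
$$T(x,y,z)=\sum_{(W',Z_1,\dots,Z_r)}\ \sum_j\sum_{S\in\cS_j}
\Psi_j(x|_{W'},y|_{W'})_S\ g_{j,S}(z|_{Z_j}).$$
The diagonal is zero because $W'\cap Z_j=\emptyset$. The sets $W'$ are disjoint, so
\eqref{psi} and H\"older's inequality give $\|T\|\leq4$.

Given a coloring $I\to[r]$, take a tuple as in Lemma \ref{descartes}(3), and find
$j,S,x,y$ in $W'$ as above. The color $j$ occurs in $W'$, so $Z_j$ has color $j$.
Let $z$ be the unit vector on $Z_j$ which corresponds to $g_{j,S}$ in Lemma
\ref{systems}. Only one term of the sum survives, and $T(x,y,z)=1$.
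\end{proof}

\begin{theorem}\label{main}
If $(*)$ holds, then there is $K=K(\bp)$ such that for every $0<\varepsilon<1$
and every $T\in\mathcal L(\bp)$ with zero diagonal, $\N$ can be partitioned into
at most $(2/\varepsilon)^K$ sets $A$ with $\|T_A\|\leq\varepsilon\|T\|$.

If $(*)$ fails, then there is $T\in\mathcal L(\bp)$ with zero diagonal and
$\|T\|\leq4$ such that every finite partition of $\N$ has a piece $A$ with
$\|T_A\|\geq1$.
\end{theorem}
\begin{proof}
The first part is Proposition \ref{positive}. For the second, write $a_k=1/p_k$
and assume, after reordering, that $a_1+\dots+a_{d-1}\geq1$. Let $i$ be least with
$a_1+\dots+a_i\geq1$, so that $2\leq i<d$. For each $r$ take the form $T_r$ of
Proposition \ref{trilinear} for the three exponents whose reciprocals are
$$a_1+\dots+a_{i-1},\qquad a_i,\qquad\min(1,a_{i+1}+\dots+a_d).$$
By H\"older's inequality the $d$-linear form
$T_r(x^1\cdots x^{i-1},\,x^i,\,x^{i+1}\cdots x^d)$ has norm at most $4$, and its
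diagonal is zero. If $a=\sum_{k\in B}a_k$, then a unit vector $x$ of $\ell_{1/a}$
is, up to unimodular factors, the product of the unit vectors
$|x|^{a_k/a}\in\ell_{p_k}$, $k\in B$. A basis vector is a product of copies of
itself. Hence in every $r$-coloring this $d$-linear form has norm at least one on
some color class.

Place these forms on disjoint subsets of $\N$ and let $T$ be their sum. Since
$\sum_ka_k\geq1$, H\"older's inequality gives $\|T\|\leq4$.
\end{proof}

\begin{theorem}\label{polynomials}
Let $d\geq2$ and $1\leq p<\infty$. The following are equivalent.
\begin{enumerate}
\item For every bounded $d$-homogeneous polynomial $f$ on $\ell_p$ which vanishes
at the basis vectors, and every $\varepsilon>0$, there is a finite partition of
$\N$ into sets $A$ with $\|f\circ P_A\|\leq\varepsilon\|f\|$.
\item $p>d-1$.
\end{enumerate}
\end{theorem}
\begin{proof}
If $p>d-1$, apply Theorem \ref{main} to the symmetric $d$-linear form of $f$. It has
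zero diagonal, and by polarization its norm is at most $d^d\|f\|/d!$.

Let $p\leq d-1$ and $r\geq2$. By a theorem of Kostochka and R\"odl \cite{kr}, there
are finite $d$-uniform hypergraphs of arbitrarily large girth which have a
monochromatic edge in every $r$-coloring and whose degrees are at most
$D=\lceil dr^{d-1}\log r\rceil$. Take one with girth greater than $D^{d-1}+2$, and
let $f_r(x)=\sum_ex_e$, the sum being over its edges. In every $r$-coloring, $f_r$
has norm at least $d^{-d/p}$ on some color class.

We check that $\|f_r\|\leq2$. Let $\|x\|_p\leq1$, so that
$\sum_i|x_i|^{d-1}\leq1$. The set $S=\{i:|x_i|>1/D\}$ has at most $D^{d-1}$ points,
so the edges contained in it form a forest. They can be listed so that each edge
$e$ has a subset $e'$ of $d-1$ points which lie in no earlier edge. For the other
edges let $e'$ be obtained by deleting a point outside $S$. In both cases
$|x_{e'}|\leq\sum_{i\in e'}|x_i|^{d-1}$. So the edges of the first kind contribute
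at most $1$ to $|f_r(x)|$, and those of the second kind at most $D^{-1}\cdot D=1$.

Since $p\leq d$, the sum of the polynomials $f_r$, placed on disjoint subsets of
$\N$, has norm at most $2$. It violates (1).
\end{proof}

\section{Rosenthal families and extensions of characters}

\begin{theorem}\label{ultrafilters}
All nonprincipal ultrafilters on $\N$ are $\bp$-Rosenthal families if and only if
$(*)$ holds.
\end{theorem}
\begin{proof}
If $(*)$ holds, we argue as in \cite{kmc}: an ultrafilter contains one of the pieces
given by Theorem \ref{main}. If $(*)$ fails, let $T$ be the form from the second
part of that theorem. The sets $A$ with $\|T_A\|<1$ include all singletons, and no
finitely many of them cover $\N$. So their complements belong to one nonprincipal
ultrafilter, and $\|T_A\|\geq1\geq\|T\|/4$ for all its members $A$.
\end{proof}

\begin{theorem}\label{extension}
Suppose that $\sum_k1/p_k=1$ and that $u$ is an ultrafilter on $\N$. The
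functional $D_\lambda\mapsto\lim_u\lambda$ has exactly one extension of norm one
to $\mathcal L(\bp)$.
\end{theorem}
\begin{proof}
One such extension is $T\mapsto\lim_{i\to u}T(e_i,\dots,e_i)$. Let $\psi$ be any
extension of norm one. Every form is the sum of a diagonal form and a form $T$ with
zero diagonal, so it suffices to show that $\psi(T)=0$ for the latter.

Let $A\in u$. Suppose that a form $S$ of norm at most one depends on $x^k$ only
through $P_{\N\setminus A}x^k$, and let $q>1$ be the exponent conjugate to $p_k$.
For a scalar $t$ and unit vectors $x^1,\dots,x^d$ we have
$$|(D_{1_A}+tS)(x^1,\dots,x^d)|\leq\|P_Ax^k\|_{p_k}+|t|\,
\|P_{\N\setminus A}x^k\|_{p_k}\leq(1+|t|^q)^{1/q}.$$
So $|1+t\psi(S)|\leq1+o(|t|)$ as $t\to0$, which forces $\psi(S)=0$. The form
$T-T_A$ is a sum of $d$ multiples of forms of this kind. Hence
$|\psi(T)|=|\psi(T_A)|\leq\|T_A\|$ for all $A\in u$. By Theorem \ref{main} the
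infimum of the right-hand side is zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{as} E. Akbas, S. Sra, \emph{Boolean small-ball inequalities for
discrepancy theory}, arXiv:2609.20785.

\bibitem{alon-spencer} N. Alon, J. Spencer, \emph{The probabilistic method},
4th ed., Wiley, 2016.

\bibitem{anderson} J. Anderson, \emph{Extensions, restrictions, and
representations of states on $C^*$-algebras}, Trans. Amer. Math. Soc. 249 (1979),
303--329.

\bibitem{bms} J. Balogh, R. Morris, W. Samotij, \emph{Independent sets in
hypergraphs}, J. Amer. Math. Soc. 28 (2015), 669--709.

\bibitem{bansal} N. Bansal, \emph{A simple walk for algorithmic Kadison--Singer},
arXiv:2612.50729.

\bibitem{bl} Y. Bilu, N. Linial, \emph{Lifts, discrepancy and nearly optimal
spectral gap}, Combinatorica 26 (2006), 495--519.

\bibitem{bt1} J. Bourgain, L. Tzafriri, \emph{Invertibility of ``large''
submatrices with applications to the geometry of Banach spaces and harmonic
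analysis}, Israel J. Math. 57 (1987), 137--224.

\bibitem{bt2} J. Bourgain, L. Tzafriri, \emph{On a problem of Kadison and Singer},
J. Reine Angew. Math. 420 (1991), 1--43.

\bibitem{bownik} M. Bownik, \emph{The Kadison--Singer problem}, arXiv:1702.04578.

\bibitem{ej} E. Ezeunala, H. Jiang, \emph{Kadison--Singer in deterministic
polynomial time}, arXiv:2609.17266.

\bibitem{ks} R. Kadison, I. Singer, \emph{Extensions of pure states}, Amer. J.
Math. 81 (1959), 383--400.

\bibitem{kathuria} T. Kathuria, \emph{A walk from free probability to matrix
discrepancy II: Weaver's problem and the Kadison--Singer conjecture},
arXiv:2609.18913.

\bibitem{kllm} P. Keevash, N. Lifshitz, E. Long, D. Minzer,
\emph{Hypercontractivity for global functions and sharp thresholds}, J. Amer. Math.
Soc. 37 (2024), 245--279.

\bibitem{kn} A. Kostochka, J. Ne\v set\v ril, \emph{Properties of Descartes'
construction of triangle-free graphs with high chromatic number}, Combin. Probab.
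Comput. 8 (1999), 467--472.

\bibitem{kr} A. Kostochka, V. R\"odl, \emph{Constructions of sparse uniform
hypergraphs with high chromatic number}, Random Structures Algorithms 36 (2010),
46--56.

\bibitem{kmc} P. Koszmider, A. Mart\'\i nez-Celis, \emph{Rosenthal families,
pavings and generic cardinal invariants}, arXiv:1911.01336.

\bibitem{kp} R. Koteck\'y, D. Preiss, \emph{Cluster expansion for abstract polymer
models}, Comm. Math. Phys. 103 (1986), 491--498.

\bibitem{mss} A. Marcus, D. Spielman, N. Srivastava, \emph{Interlacing families
II: Mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of
Math. 182 (2015), 327--350.

\bibitem{odonnell} R. O'Donnell, \emph{Analysis of Boolean functions}, Cambridge
University Press, 2014.

\bibitem{pisier} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de
B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. V, \'Ecole
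Polytechnique, Palaiseau.

\bibitem{st} D. Saxton, A. Thomason, \emph{Hypergraph containers}, Invent. Math.
201 (2015), 925--992.

\bibitem{schechtman} G. Schechtman, \emph{Three observations regarding Schatten
$p$ classes}, J. Operator Theory 75 (2016), 139--149.

\bibitem{sobota} D. Sobota, \emph{Families of sets related to Rosenthal's lemma},
Arch. Math. Logic 58 (2019), 53--69.

\end{thebibliography}

\end{document}
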